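\documentclass[leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\RM}{\mathbb R}
\newcommand{\CM}{\mathbb C}
\newcommand{\CH}{\mathbb{CH}}
\newcommand{\E}{\mathcal E}
\newcommand{\U}{\mathbb U}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Positive mass with complex hyperbolic infinity]
{A positive mass theorem for asymptotically\\ complex hyperbolic four-manifolds\\
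without the K\"ahler assumption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the complete K\"ahler--Einstein metric of any smoothly bounded strictly
pseudoconvex domain in $\CM^2$ is the unique minimizer of the volume-renormalized mass
among all Riemannian metrics on the domain that are asymptotic to it and have at least its
scalar curvature. This is a special case of a lower bound for the mass on arbitrary strong
symplectic fillings of the boundary. No holonomy or spin condition is imposed.
\end{abstract}

\maketitle

\section*{Introduction}

The positive mass theorem singles out Euclidean space and real hyperbolic space among the
manifolds that share their geometry at infinity and their lower bound on scalar curvature.
The two masses come from a single construction, described by B.~Michel \cite{michel}. Its
input is a static potential of the model, that is, a function in the kernel of the adjoint of
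the linearized scalar curvature. M.~Herzlich \cite{herzlich-ricci} obtained these potentials
as divergences of conformal Killing fields, and deduced that both masses are fluxes of the
Einstein tensor. One would like to know which other Einstein models have a mass, and whether
that mass is positive.

The first case to consider is the complex hyperbolic plane $\CH^2$, together with the
infinite-dimensional family of K\"ahler--Einstein metrics that S.-Y.~Cheng and S.-T.~Yau
\cite{cheng-yau} built on strictly pseudoconvex domains. These metrics have no static
potential. By a theorem of J.~Corvino \cite{corvino}, their scalar curvature can therefore
be increased by compactly supported deformations, which no flux at infinity detects. The
rigidity theorems of Herzlich \cite{herzlich-ch} and of H.~Boualem and Herzlich
\cite{boualem-herzlich}, and the positive mass theorem of D.~Maerten and V.~Minerbe
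\cite{maerten-minerbe}, avoid this difficulty by considering only K\"ahler competitors.

Here we remove the K\"ahler assumption in real dimension four. The invariant we use is the
flux corrected by a volume term, which M.~Dahl, K.~Kr\"oncke and S.~McCormick \cite{dkm}
introduced for real hyperbolic ends; for its positivity in dimension three, see
\cite{brendle-chodosh,dkm,volume-comparison}. We show that this mass is nonnegative for
every metric on a strictly pseudoconvex domain of $\CM^2$ that is asymptotic to the
Cheng--Yau metric and has at least its scalar curvature, and that it vanishes only for the
Cheng--Yau metric. On another symplectic filling of the boundary, the mass is at least the
difference of the characteristic numbers $2\chi+3\sign$. The precise statements are
Theorems~\ref{th-main} and~\ref{th-rigid}. For the model $\CH^2$ they apply to every
oriented manifold with $b_1=b^+=0$. The method is four-dimensional, and it leaves open
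whether the topological hypothesis is needed for $\CH^2$.

Our inequality is a noncompact counterpart of C.~LeBrun's Seiberg--Witten volume estimate
for closed complex surfaces \cite{lebrun}. The equations were studied on symplectic cones by
P.~Kronheimer and T.~Mrowka \cite{km} and on complex hyperbolic cusps by O.~Biquard
\cite{biquard}. The closest earlier work is that of Y.~Rollin \cite{rollin}, who solved them
on complex hyperbolic ends and proved that $\CH^2$ is rigid among \emph{Einstein} metrics on
the ball. We do not solve the equations on the open manifold. We close up the end of the
model with an arbitrarily small loss of scalar curvature, and perturb the equations by the
defect of the Einstein equation on the added piece. The very large volume of that piece then
cancels, and what remains is the mass.

\section{Basic facts}

All manifolds below are smooth, connected and oriented. On a complex surface we write
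$dd^c=\frac i2\partial\bar\partial$. A K\"ahler form has norm $\sqrt2$, and $\CH^2$ has
holomorphic sectional curvature $-4$ and scalar curvature $-24$.

\begin{defi}\label{def-model}
A \emph{model} is a relatively compact domain $X$ in a complex surface, with smooth connected
strictly pseudoconvex boundary, equipped with a K\"ahler metric $b$ such that $\Ric^b=-6b$
and, near $\partial X$,
$$\omega_b=dd^c(-\log\rho+u).$$
Here $\rho$ is a defining function, positive in $X$, with $dd^c(-\rho)>0$ near $\partial X$,
and $u$ tends to zero at $\partial X$ together with all its $b$-covariant derivatives.
\end{defi}

Every smoothly bounded strictly pseudoconvex domain in $\CM^2$ carries such a metric
\cite{cheng-yau,lee-melrose}, and the ball gives $\CH^2$. A model is complete and has
bounded geometry. Near infinity the function $r=-\frac12\log\rho$ has bounded derivatives,
$|dr|$ tends to $1$, and the level sets $S_r$ have area $O(e^{4r})$. We denote by $X_r$ the
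compact region bounded by $S_r$.

\begin{defi}\label{def-ach}
A complete Riemannian four-manifold $(M,g)$ is \emph{asymptotically complex hyperbolic} with
model $(X,b)$ if the complements of compact sets in $M$ and in $X$ are identified by an
orientation-preserving diffeomorphism (the chart) under which $h=g-b$ satisfies
$$|h|+|\nabla h|+|\nabla^2h|=O(e^{-\tau r})\qquad\text{for some }\tau>2 .$$
We write $M_r$ for the compact region of $M$ bounded by $S_r$, and $\overline M$ for the
compact manifold $M\cup\partial X$.
\end{defi}

A static potential of $b$ would solve $\Hess V=2Vb$, so that
$$R(Y,Y')\nabla V=2\bigl(dV(Y)Y'-dV(Y')Y\bigr).$$
The left-hand side is unchanged when $(Y,Y')$ is replaced by $(JY,JY')$. Taking $Y=\nabla V$
and $Y'$ orthogonal to $Y$ and $JY$, we find $dV=0$, hence $V=0$.

The density $(\Scal^g+12)\,dv_g$, on the other hand, has a linearization at $b$ which is a
divergence. Indeed, with $\U=\dive_bh-d\tr_bh$, Taylor's formula gives
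\begin{equation}\label{eq-taylor}
(\Scal^g+24)\,dv_g=(\dive_b\U)\,dv_b+12\,(dv_g-dv_b)+\mathcal Q(h)\,dv_b ,
\end{equation}
where $|\mathcal Q(h)|\leq C(|h|^2+|\nabla h|^2+|h||\nabla^2h|)$ is integrable because
$\tau>2$. Set
$$\mu(r)=\int_{S_r}\U(\nu)\,dv_{S_r}+12\bigl(\vol_g(M_r)-\vol_b(X_r)\bigr),$$
where the outer normal $\nu$ and the area element are those of $b$. By \eqref{eq-taylor},
the number
\begin{equation}\label{eq-E}
\E(g)=\mu(R)-\int_{M_R}(\Scal^g+24)\,dv_g-\int_{\{r>R\}}\mathcal Q(h)\,dv_b
\end{equation}
does not depend on the large radius $R$.

\begin{defi}
If $\Scal^g\geq-24$, the \emph{mass} of $(M,g)$ is the element of $\RM\cup\{+\infty\}$
given by
$$m(g)=\frac{3}{2\pi^2}\lim_{r\to\infty}\mu(r)
=\frac{3}{2\pi^2}\Bigl(\E(g)+\int_M(\Scal^g+24)\,dv_g\Bigr).$$
\end{defi}

Any other exhaustion gives the same limit. So does a change of chart by $\exp\xi$, where
$\xi$ and three of its derivatives are $O(e^{-\tau r})$: up to terms that tend to zero, the
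flux changes by $2\int_{S_r}\Ric^b(\xi,\nu)$ and the volume by $\int_{S_r}b(\xi,\nu)$.
We shall not need this invariance, since our theorems hold in every chart.

The complex tangencies of $\partial X$ form a contact structure. A \emph{strong symplectic
filling} of $\partial X$ is a compact symplectic manifold with oriented boundary
$\partial X$ whose symplectic form has, near the boundary, a primitive that restricts to a
contact form for this cooriented structure.

\begin{defi}\label{def-adm}
We call $M$ \emph{admissible} if $\overline M$ is an interior connected sum
$\overline M_0\mathbin{\#}N$, where $\overline M_0$ is a strong symplectic filling of
$\partial X$ and $N$ is closed with $b_1(N)=b^+(N)=0$. Given such a decomposition, we put
$$\kappa=(2\chi+3\sign)(\overline M_0)-(2\chi+3\sign)(\overline X).$$
\end{defi}

This is a condition on the smooth manifold only: the metric $g$ need not be related to the
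symplectic form. The manifold $X$ and its blow-ups are admissible with $\kappa=0$. When $X$
is the ball, so is every $M$ with $b_1=b^+=0$.

We end this section with what we need from Seiberg--Witten theory. Let $\mathfrak s$ be a
spin$^c$ structure on a Riemannian four-manifold $Z$, and $A$ a unitary connection on its
determinant line. We denote by $F$ its real curvature form, so that
$[F]=2\pi c_1(\mathfrak s)$. For a positive spinor $\psi$, let $q(\psi)$ be the self-dual
$2$-form such that $\langle\xi,q(\psi)\rangle=\langle i\xi\cdot\psi,\psi\rangle$ for all
real $2$-forms $\xi$. Then $|q(\psi)|^2=2|\psi|^4$, and the Lichnerowicz formula reads
\begin{equation}\label{eq-lich}
D_A^2=\nabla_A^*\nabla_A+\tfrac14\Scal-\tfrac i2F\cdot{}.
\end{equation}
If $Z$ is closed with $b^+\geq2$ and the Seiberg--Witten invariant of $\mathfrak s$ is
nonzero, then the equations
\begin{equation}\label{eq-sw}
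D_A\psi=0,\qquad (F-\varpi)^+=-6\,q(\psi)
\end{equation}
have a smooth solution for every metric and every real $2$-form $\varpi$. We use three
published results.
\begin{enumerate}
\item[(1)] The canonical spin$^c$ structure $\mathfrak s_0$ of a closed symplectic
four-manifold $Z_0$ with $b^+\geq2$ has invariant $\pm1$ (Taubes \cite{taubes}).
\item[(2)] A closed four-manifold $N$ with $b_1=b^+=0$ has a spin$^c$ structure
$\mathfrak s_N$ with $c_1(\mathfrak s_N)^2=-b_2(N)$ (Donaldson \cite{donaldson}). For any
such structure, $\mathfrak s_0\mathbin{\#}\mathfrak s_N$ has nonzero invariant on
$Z_0\mathbin{\#}N$ (Kotschick, Morgan and Taubes \cite{kmt}).
\item[(3)] Every closed contact three-manifold has a concave symplectic filling, or
\emph{cap}, with $b^+\geq2$ (Etnyre and Honda \cite{etnyre-honda}). After rescaling, a cap
can be glued symplectically to any strong filling.
\end{enumerate}

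\section{Positivity in the strictly pseudoconvex case}

The proof rests on two lemmas. The first closes up the model, and the second controls the
Lichnerowicz formula on the piece that has been added.

An almost K\"ahler four-manifold with symplectic form $\omega$ has a canonical unit spinor
$\psi_0$, with $q(\psi_0)=\omega$. There is a unique connection $A_0$ on the anticanonical
bundle for which $B=\nabla_{A_0}\psi_0$ is orthogonal to $\psi_0$, and it satisfies
$D_{A_0}\psi_0=0$ \cite{taubes}. We denote its real curvature form by $F_0$. Where the metric
is K\"ahler, $B=0$ and $F_0$ is the Ricci form.

Put $\eta=dd^c(-\rho)$ and $\zeta=d\rho\wedge d^c\rho$. Fix $\delta\in(0,1)$ so small that
$\{|\rho|\leq4\delta\}$ is a collar of $\partial X$ on which $\eta>0$ and $d\rho\neq0$. The
K\"ahler form
$$\omega_*=\delta\,dd^ce^{-\rho/\delta}=e^{-\rho/\delta}(\eta+\delta^{-1}\zeta)$$
has a primitive that restricts to a contact form on each level set of $\rho$. We attach a cap
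with $b^+\geq2$ to the outer boundary of the collar, and call $Z_X\supset X$ the resulting
closed manifold. The form $\omega_*$ extends symplectically over the cap. We extend the
complex structure over the cap as an almost complex structure $J$ compatible with
$\omega_*$. These choices are made once and for all.

\begin{lemm}[Closing the end]\label{lem-close}
For every large $R$ there is an almost K\"ahler metric $\hat g_R$ on $(Z_X,J)$ which equals
$b$ on $X_{R+2}$ and satisfies
$$\Scal^{\hat g_R}-4|B|^2\geq-24-\varepsilon_R ,$$
where $\varepsilon_R>0$ tends to zero as $R\to\infty$.
\end{lemm}

\begin{proof}
We first cut off $u$ between $S_{R+2}$ and $S_{R+3}$. This changes the metric by $o(1)$ in
$C^2$, so the scalar curvature there is $-24+o(1)$. Beyond $S_{R+3}$ the K\"ahler form is now
$dd^c(-\log\rho)=\rho^{-1}\eta+\rho^{-2}\zeta$. We shall replace it by
\begin{equation}\label{eq-ansatz}
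\omega=d\bigl(w\,d^c(-\rho)\bigr)=w\,\eta+\Theta(w)\,\zeta,
\qquad \frac{dw}{d\rho}=-\Theta(w),
\end{equation}
where $w=\rho^{-1}$ and $\Theta=w^2$ as long as $w\leq w_0:=e^{2(R+3)}$.

Suppose that $\Theta\geq w$ and that $w\Theta'/\Theta$ and $w^2\Theta''/\Theta$ are bounded.
We claim that the K\"ahler metric \eqref{eq-ansatz} on the collar has
\begin{equation}\label{eq-scal}
\Scal=-\frac{4\,(w\Theta)''}{w}+O(w^{-1}),
\end{equation}
with a constant depending only on these bounds and on $\rho$. To see this, write
$\eta^2=2a\,\eta\wedge\zeta$, where $a$ is a fixed positive function, and set
$x=w/\Theta\leq1$. Then $\omega^2=2w\Theta(1+ax)\,\eta\wedge\zeta$. For the trace
$\tr\xi=2\,\xi\wedge\omega/\omega^2$ we get
$$\tr\eta=\frac{1+2ax}{w(1+ax)},\qquad \tr\zeta=\frac1{\Theta(1+ax)} .$$
Since $\omega\geq w\eta$, a $(1,1)$-form that is bounded with respect to $\eta$ has trace
$O(w^{-1})$. The formula for the Ricci form therefore gives
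$$\Scal=-4\tr dd^c\log(w\Theta)-4\tr dd^c\log(1+ax)+O(w^{-1}).$$
With $P=(w\Theta)'/w$ we have $dd^c\log(w\Theta)=P\eta+\Theta P'\zeta$. Both $P/w$ and $P'$
are $O(\Theta/w^2)$, so the trace of this form is
$$\frac Pw+P'+O\Bigl(\frac{x\Theta}{w^2}\Bigr)=\frac{(w\Theta)''}{w}+O(w^{-1}).$$
Moreover $dx/d\rho=O(1)$ and $d^2x/d\rho^2=O(\Theta/w)$. Hence $dd^c\log(1+ax)$ is a bounded
form plus $O(\Theta/w)\,\zeta$, and its trace is $O(w^{-1})$. This proves \eqref{eq-scal}.

We now choose $\Theta$. Let $k$ be a smooth nondecreasing function, equal to $0$ on
$(-\infty,0]$ and to $2$ on $[1,\infty)$, and put
$\Theta_1(t)=t^2\exp\bigl(-\int_0^{\log t}k\bigr)$. This function is nondecreasing, equals
$t^2$ for $t\leq1$, and equals a constant $c\geq1$ for $t\geq e$. With $k$ and $k'$
evaluated at $\log t$,
$$\frac{(t\Theta_1)''}{t}=\frac{\Theta_1}{t^2}\bigl((2-k)(3-k)-k'\bigr)\leq6 .$$
Let $\Theta_2(t)\geq\max(1,t)$ be smooth, equal to $1$ for $t\leq\frac12$ and to $t$ for
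$t\geq2$. We set
$$\Theta(w)=w_0^2\;\Theta_1\Bigl(\frac w{w_0}\Bigr)\,
\Theta_2\Bigl(\frac{w}{c\delta w_0^2}\Bigr).$$
For large $R$ the two factors vary on disjoint intervals, and the hypotheses of
\eqref{eq-scal} hold uniformly in $R$. For $w\leq\frac12c\delta w_0^2$ we have
$(w\Theta)''/w\leq6$. For larger $w$ we have $\Theta=O(w)$, so that
$(w\Theta)''/w=O(w^{-1})$. Thus $\Scal\geq-24-Cw_0^{-1}$ wherever $w\geq w_0$.

Finally, $\Theta=w/\delta$ for $w\geq w_1:=2c\delta w_0^2$. The value $w_1$ is reached at
$$\rho=\frac1{w_0}-\int_{w_0}^{w_1}\frac{dw}{\Theta}\geq-\frac e{w_0}-2\delta>-3\delta .$$
From there on $w=\lambda e^{-\rho/\delta}$, with a constant $\lambda\geq e^{-3}w_1$, and so
$\omega=\lambda\omega_*$. We use $\lambda\omega_*$ on the rest of $Z_X$. Both $\Scal$ and
$|B|^2$ are $O(\lambda^{-1})$ there, which completes the proof.
\end{proof}

The second lemma is a form of a computation of Taubes \cite{taubes}. Given a positive spinor
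of the canonical spin$^c$ structure, we write $\psi=\alpha\psi_0+\beta$ with $\beta$
orthogonal to $\psi_0$. Then
\begin{equation}\label{eq-algebra}
\langle\omega,q(\psi)\rangle=2|\psi|^2-4|\beta|^2,\qquad
|q(\psi)-\omega|^2=2(|\psi|^2-1)^2+8|\beta|^2 .
\end{equation}

\begin{lemm}\label{lem-taubes}
Let $W$ be a compact almost K\"ahler four-manifold which is K\"ahler near its boundary. For
every unitary connection $A$ and every positive spinor $\psi$ of the canonical spin$^c$
structure,
$$\int_W\Bigl(|\nabla_A\psi|^2+\tfrac14\Scal|\psi|^2
-\tfrac12\langle F_0,q(\psi)\rangle\Bigr)
\geq\tfrac12\int_W\bigl(\Scal-4|B|^2\bigr)|\beta|^2 .$$
\end{lemm}

\begin{proof}
The integrand on the left is $|\nabla_A\psi|^2+\langle\mathcal R\psi,\psi\rangle$, where
$\mathcal R=\frac14\Scal-\frac i2F_0\cdot{}$ is Hermitian with trace $\frac12\Scal$ on
positive spinors. Formula \eqref{eq-lich} applied to $\psi_0$ gives
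$\mathcal R\psi_0=-\nabla_{A_0}^*B$. As $B$ is orthogonal to $\psi_0$, it follows that
$$\langle\mathcal R\psi_0,\psi_0\rangle=-|B|^2,\qquad
\langle\mathcal R\beta,\beta\rangle=\bigl(\tfrac12\Scal+|B|^2\bigr)|\beta|^2 .$$
Define the $1$-form $\theta$ by $\nabla_A(\alpha\psi_0)=\theta\otimes\psi_0+\alpha B$, and
write $B_\theta=\sum_j\theta(e_j)B(e_j)$ in an orthonormal frame. Since $B$ vanishes near
$\partial W$, an integration by parts gives
$$\int_W\langle\alpha\mathcal R\psi_0,\beta\rangle
=-\int_W\bigl(\langle\alpha B,\nabla_A\beta\rangle+\langle B_\theta,\beta\rangle\bigr).$$
With $T=\theta\otimes\psi_0+\nabla_A\beta$ we also have
$$|\nabla_A\psi|^2=|T|^2+|\alpha|^2|B|^2+2\re\langle\alpha B,\nabla_A\beta\rangle .$$
The left-hand side of the lemma is thus equal to
$$\int_W\Bigl(|T|^2-2\re\langle B_\theta,\beta\rangle
+\bigl(\tfrac12\Scal+|B|^2\bigr)|\beta|^2\Bigr).$$
Differentiating $\langle\beta,\psi_0\rangle=0$ shows that
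$\theta=\langle T,\psi_0\rangle+\langle\beta,B\rangle$. Hence
$$2|\langle B_\theta,\beta\rangle|\leq2|B||\beta|\bigl(|T|+|B||\beta|\bigr)
\leq|T|^2+3|B|^2|\beta|^2,$$
and the lemma follows.
\end{proof}

We can now prove the main result. We include a version with no sign condition on the
curvature, which will be useful in the last two sections.

\begin{theo}\label{th-main}
Let $(M,g)$ be an admissible asymptotically complex hyperbolic four-manifold. If
$\Scal^g\geq-24$, then
$$m(g)\geq\kappa .$$
In particular $m(g)\geq0$ if $M=X$, or if the model is $\CH^2$ and $b_1(M)=b^+(M)=0$.

More generally, whatever the scalar curvature, every continuous integrable function $p\geq0$
with $p=O(e^{-\tau r})$ satisfies
\begin{equation}\label{eq-general}
\E(g)+\int_Mp\,dv_g+\frac1{48}\int_M(\Scal^g+24-p)^2\,dv_g\ \geq\ \frac{2\pi^2}3\,\kappa .
\end{equation}
\end{theo}

\begin{proof}
If the mass is finite, the first assertion is the case $p=\Scal^g+24$ of
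\eqref{eq-general}. We prove \eqref{eq-general} in four steps. Constants $C$ are independent
of $R$.

\smallskip
\emph{Step 1: cutting off.} Let $\chi_R$ be a translate of a fixed cut-off function of $r$,
equal to $1$ on $M_R$ and to $0$ outside $M_{R+1}$. Put $g_R=\chi_Rg+(1-\chi_R)b$ and
$$p_R=\chi_Rp,\qquad f_R=\Scal^{g_R}+24-p_R .$$
Both functions are supported in $M_{R+1}$ and are $O(e^{-\tau R})$ outside $M_R$. The
integrals of $\mathcal Q(h)$ and $\mathcal Q(\chi_Rh)$ over $\{r>R\}$ are
$O(e^{(4-2\tau)R})$. Using \eqref{eq-E}, and integrating from now on with respect to $g_R$,
we get
\begin{equation}\label{eq-limits}
\E(g_R)\to\E(g),\qquad \int p_R\to\int_Mp\,dv_g,\qquad
\int f_R^2\to\int_M(\Scal^g+24-p)^2dv_g .
\end{equation}
As $g_R=b$ outside $M_{R+1}$, we also have
\begin{equation}\label{eq-ER}
\E(g_R)+\int p_R=12\,V_R-\int f_R,\qquad V_R:=\vol_{g_R}(M_{R+1})-\vol_b(X_{R+1}).
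\end{equation}

\smallskip
\emph{Step 2: the closed manifold.} Let $Z$ and $Z_0$ be obtained from $Z_X$ by replacing
$\overline X$ with $\overline M$ and with $\overline M_0$, so that $Z=Z_0\mathbin{\#}N$.
These manifolds do not depend on $R$. The piece $W=Z\setminus\operatorname{int}M_{R+1}$ is
common to $Z$, $Z_0$ and $Z_X$, and it retracts onto the cap. We extend $g_R$ from $M_{R+1}$
to $Z$ by using $\hat g_R$ on $W$.

By Gray's theorem the level sets of $\rho$ in the collar are contactomorphic through an
isotopy. Hence $Z_0$ has a symplectic form which is a positive multiple of $\omega_*$ on the
cap, and $b^+(Z_0)\geq2$. Its canonical structure $\mathfrak s_0$ restricts on $W$ to that
of $J$.

Let $\hat\omega$ and $F_0$ be the symplectic form and the canonical curvature form of
$\hat g_R$. The closed form
$$\varpi=F_0+6\,\hat\omega$$
vanishes on $X_{R+2}$, because $b$ is Einstein. It is supported in the interior of $W$, and
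we regard it as a closed form on $Z$ and on $Z_0$. Let
$\Gamma=2\pi c_1(\mathfrak s_0)-[\varpi]\in H^2(Z_0;\RM)\subset H^2(Z;\RM)$. Then
\begin{align*}
\Gamma^2&=4\pi^2c_1^2(Z_0)-2\int_WF_0\wedge\varpi+\int_W\varpi\wedge\varpi,\\
72\vol(Z_X,\hat g_R)=\int_{Z_X}(F_0-\varpi)^2
&=4\pi^2c_1^2(Z_X)-2\int_WF_0\wedge\varpi+\int_W\varpi\wedge\varpi .
\end{align*}
Now $c_1^2=2\chi+3\sign$, and both $\chi$ and $\sign$ are additive under gluing along a
closed three-manifold. Therefore
\begin{equation}\label{eq-Gamma}
\Gamma^2=4\pi^2\kappa+72\vol(Z_X,\hat g_R).
\end{equation}

Let $\sigma=2\pi c_1(\mathfrak s_N)$, and denote by $\Gamma^+$ and $\sigma^+$ the self-dual
parts of the $g_R$-harmonic representatives. As in \cite{lebrun}, we replace $\mathfrak s_N$
by its conjugate if necessary, so that $\Gamma^+\cdot\sigma^+\geq0$. Let $(A,\psi)$ solve
\eqref{eq-sw} for $\mathfrak s_0\mathbin{\#}\mathfrak s_N$, the metric $g_R$ and the
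form $\varpi$. The closed form $G=F-\varpi$ represents $\Gamma+\sigma$, so in $L^2$ norms
$$\|G^+\|^2\geq\|\Gamma^++\sigma^+\|^2\geq\|\Gamma^+\|^2\geq\Gamma^2 .$$
Put $\Lambda=\|G^+\|^2-\Gamma^2\geq0$. Since $(\Gamma+\sigma)^2=\Gamma^2-4\pi^2b_2(N)$,
\begin{equation}\label{eq-Gminus}
\|G^-\|^2=\Lambda+4\pi^2b_2(N).
\end{equation}
Moreover $|G^+|^2=72|\psi|^4$ and $\vol(Z,g_R)=\vol(Z_X,\hat g_R)+V_R$. Thus
\eqref{eq-Gamma} becomes
\begin{equation}\label{eq-quartic}
12\int_Z(|\psi|^4-1)=\frac{2\pi^2}3\,\kappa+\frac\Lambda6-12\,V_R .
\end{equation}

\smallskip
\emph{Step 3: an a priori bound.} The form $\omega_b$ is exact near infinity, so we may fix
a closed $2$-form on $M$ that equals $\omega_b$ outside some $M_{R_0}$. Let $\omega'$ be the
closed form on $Z$ that equals this form on $M_{R+1}$ and $\hat\omega$ on $W$. Its
anti-self-dual part is $O(e^{-\tau r})$ on the end and vanishes on $W$, so
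$\|(\omega')^-\|\leq C$.

The form $\varpi-6\omega'$ is independent of $R$ on $M_{R_0}$ and equals $F_0$ elsewhere. For
two values of $R$, the forms $F_0$ are the curvatures of two connections on the same complex
line bundle which agree near $X_{R_0}$. The cohomology class of $\varpi-6\omega'$ is
therefore independent of $R$. It follows that the closed form $H=G+6\omega'$ satisfies
$\|H^+\|^2-\|H^-\|^2=[H]^2\leq C$. As $H^+=-6\bigl(q(\psi)-(\omega')^+\bigr)$, we deduce
from \eqref{eq-algebra} and \eqref{eq-Gminus} that
\begin{equation}\label{eq-apriori}
8\int_W|\beta|^2\leq\int_Z\bigl|q(\psi)-(\omega')^+\bigr|^2\leq C(1+\Lambda).
\end{equation}

\smallskip
\emph{Step 4: the Lichnerowicz formula.} By \eqref{eq-lich} and \eqref{eq-sw},
$$0=\int_Z\Bigl(|\nabla_A\psi|^2+\tfrac14\Scal^{g_R}|\psi|^2
-\tfrac12\langle\varpi,q(\psi)\rangle\Bigr)+6\int_Z|\psi|^4 .$$
On $M_{R+1}$ we have $\varpi=0$ and $\Scal^{g_R}=-24+p_R+f_R$. By Lemmas \ref{lem-close}
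and \ref{lem-taubes} and by \eqref{eq-algebra}, the contribution of $W$ to the first integral
is at least
$$\int_W\Bigl(-\tfrac12(24+\varepsilon_R)|\beta|^2-3\langle\hat\omega,q(\psi)\rangle\Bigr)
=-\int_W\Bigl(6|\psi|^2+\tfrac12\varepsilon_R|\beta|^2\Bigr).$$
Multiplying by $4$, we obtain
$$0\geq4\int_{M_{R+1}}|\nabla_A\psi|^2+\int_Z(p_R+f_R)|\psi|^2
+24\int_Z(|\psi|^4-|\psi|^2)-2\varepsilon_R\int_W|\beta|^2 .$$
We insert the identity
$$24(|\psi|^4-|\psi|^2)+f_R|\psi|^2
=12(|\psi|^4-1)+f_R+12\Bigl(|\psi|^2-1+\frac{f_R}{24}\Bigr)^2-\frac{f_R^2}{48}$$
and use \eqref{eq-ER}, \eqref{eq-quartic} and \eqref{eq-apriori}. For large $R$ the error
$C\varepsilon_R\Lambda$ is at most $\Lambda/12$, and we arrive at
\begin{equation}\label{eq-final}
\begin{split}
\E(g_R)&+\int p_R+\frac1{48}\int f_R^2-\frac{2\pi^2}3\,\kappa+C\varepsilon_R\\
&\geq\ \frac\Lambda{12}+4\int_{M_{R+1}}|\nabla_A\psi|^2+\int_Zp_R|\psi|^2
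+12\int_Z\Bigl(|\psi|^2-1+\frac{f_R}{24}\Bigr)^2 .
\end{split}
\end{equation}
The right-hand side is nonnegative. Letting $R\to\infty$ and using \eqref{eq-limits} gives
\eqref{eq-general}.
\end{proof}

\section{The case of equality}

The terms on the right of \eqref{eq-final} force a metric of least mass to be K\"ahler. For
a domain of $\CM^2$, the $L^2$ theory of the $\bar\partial$-operator then identifies its
complex structure.

\begin{theo}\label{th-rigid}
Let $(M,g)$ be an admissible asymptotically complex hyperbolic four-manifold with
$\Scal^g\geq-24$.
\begin{enumerate}
\item[(1)] If $m(g)=\kappa$, then $g$ is K\"ahler--Einstein, and its K\"ahler form differs
from $\omega_b$ near infinity by a square-integrable form.
\item[(2)] Suppose that $M=X$ is a domain in $\CM^2$ and that the chart is the identity. If
$m(g)=0$, then $(M,g)$ is isometric to $(X,b)$.
\end{enumerate}
\end{theo}

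\begin{proof}
(1) Take $p=\Scal^g+24$ in the previous proof, and write $\psi_R$ for the spinor obtained
there. Then $f_R\to0$ in $L^2$ and the left-hand side of \eqref{eq-final} tends to zero.
Hence $\Lambda\to0$, and on each compact subset of $M$ we have $|\psi_R|^2\to1$ and
$\nabla_A\psi_R\to0$ in $L^2$. Since $\int p_R|\psi_R|^2\to0$ as well, $p$ vanishes, that is,
$\Scal^g=-24$.

We have $|q(\psi_R)|=\sqrt2\,|\psi_R|^2$ and
$|\nabla q(\psi_R)|\leq C|\psi_R||\nabla_A\psi_R|$. By Rellich's theorem, a subsequence of
$q(\psi_R)$ converges in $L^1_{\mathrm{loc}}$ and almost everywhere to a parallel self-dual
form $\omega_g$ of norm $\sqrt2$. Thus $g$ is K\"ahler. Fatou's lemma applied to
\eqref{eq-apriori}, together with the bound on $(\omega')^-$, shows that
$\omega_g-\omega_b$ is square-integrable near infinity.

Now let $\dot g$ be a compactly supported symmetric $2$-tensor, and apply
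\eqref{eq-general} with $p=0$ to $g+t\dot g$. Equality holds at $t=0$, and the squared
curvature term is $O(t^2)$. So $\E(g+t\dot g)$ is stationary at $t=0$. By \eqref{eq-E} it
differs by a constant from $-\int_{M_R}(\Scal+12)\,dv$, for $R$ large, and its derivative is
therefore $\int_M\langle\Ric^g+6g,\dot g\rangle\,dv_g$. Hence $\Ric^g=-6g$.

\smallskip
(2) Let $J_g$ be the complex structure just found. It induces the same orientation as the
standard structure $J$, and $J_g-J$ is bounded and square-integrable. We may choose $\rho$
with $-\rho$ strictly plurisubharmonic near $\overline X$. The complete K\"ahler form
$dd^c(-\log\rho)$ then has a bounded primitive, so its Hodge Laplacian on square-integrable
$1$-forms has a positive lower bound \cite{donnelly-fefferman,gromov}. Such a bound means
that the $L^2$ de Rham complex is exact in degree one and that $d$ has closed range on
$1$-forms. It therefore passes to the uniformly equivalent metric $g$. As $g$ is complete and
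K\"ahler, every square-integrable $\bar\partial_g$-closed $(0,1)$-form is $\bar\partial_g$
of a square-integrable function.

The coordinates $z_1,z_2$ have bounded differentials with respect to $g$, so the forms
$\bar\partial_gz_j=\frac i2\,dz_j\circ(J_g-J)$ are bounded and square-integrable. Choose
$v_j\in L^2$ with $\bar\partial_gv_j=\bar\partial_gz_j$. In the uniform local charts of $b$,
the $g$-parallel tensor $J_g$ is bounded in $C^1$. Interior elliptic estimates then show
that $v_j$ is uniformly H\"older continuous. Being square-integrable, it tends to zero at
infinity. The map
$$\Psi=(z_1-v_1,\,z_2-v_2)\colon(X,J_g)\longrightarrow\CM^2$$
is thus holomorphic, and it extends continuously by the identity on $\partial X$.

Consequently $\Psi$ has degree one over $X$ and degree zero over
$\CM^2\setminus\overline X$. Its real Jacobian is nonnegative, and it is positive on a dense
open set. No regular value outside $\overline X$ is attained, so
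$\Psi(X)\subset\overline X$. The maximum principle for $-\rho\circ\Psi$ improves this to
$\Psi(X)\subset X$. Hence $\Psi$ is a proper holomorphic map of degree one onto $X$. A curve
contracted by $\Psi$ would have negative self-intersection, which is impossible in an open
subset of $\RM^4$. So $\Psi$ is a biholomorphism. It is an isometry from $g$ to $b$, because
a complete K\"ahler metric with $\Ric=-6g$ on a given complex manifold is unique
\cite{cheng-yau}.
\end{proof}

\section{Quotient ends and weakly pseudoconvex domains}

We give two consequences. The first is a sharp \emph{negative} lower bound for ends
asymptotic to $\CH^2/\mathbb Z_n$, where $\mathbb Z_n$ acts by scalars and $n\geq3$. Write
the round metric of $S^3$ as $\vartheta^2+\gamma$, where $\vartheta$ is the Hopf contact form,
and consider on $(x_0,\infty)\times S^3/\mathbb Z_n$ the metric
$$b_n=\frac{dx^2}{4\varphi}+\varphi\,\vartheta^2+x\,\gamma,\qquad
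\varphi=x+x^2-\frac{x_0^2+x_0^3}{x},\qquad x_0=\frac{n-2}3 .$$
This is an instance of Calabi's construction \cite{calabi}. The K\"ahler form is
$\frac12d(x\vartheta)$ and the Ricci form is
$d\bigl((2-(x\varphi)'/x)\vartheta\bigr)=-3\,d(x\vartheta)$. Since $\varphi(x_0)=0$ and
$\varphi'(x_0)=n$, the metric extends smoothly to the disc bundle $X$ of degree $-n$ over
$\mathbb{CP}^1$. The function $1/x$ is a smooth defining function of the boundary, and
$(X,b_n)$ is a model.

Replacing $\varphi$ by $x+x^2$ and $x_0$ by $0$ gives the orbifold $\CH^2/\mathbb Z_n$, and we
may define the mass relative to it by the same formula as before. The two metrics differ by
$O(x^{-3})=O(e^{-6r})$, which carries no flux. They have the same volume form, and the
region $\{x<x_0\}$ of the orbifold has volume $\pi^2x_0^2/2n$. The mass of $b_n$ relative to
the orbifold is therefore $-9x_0^2/n$, and the masses of any other metric relative to the two
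backgrounds differ by this constant. Theorems \ref{th-main} and \ref{th-rigid} give the
following.

\begin{theo}
Let $g$ be a metric on the disc bundle of degree $-n\leq-3$ over $\mathbb{CP}^1$, asymptotic
to $\CH^2/\mathbb Z_n$ at a rate $\tau>2$ in the coordinates above, with $\Scal^g\geq-24$.
Its mass relative to $\CH^2/\mathbb Z_n$ is at least $-(n-2)^2/n$. This value is attained by
$b_n$, and only by K\"ahler--Einstein metrics.
\end{theo}

The second consequence needs no regularity of the boundary. Let $\Omega\subset\CM^2$ be any
bounded pseudoconvex domain, exhausted by smoothly bounded strictly pseudoconvex domains
$\Omega_j$. After passing to a subsequence, their Cheng--Yau metrics $b_j$ converge smoothly
on compact sets to the complete K\"ahler--Einstein metric $b$ of $\Omega$
\cite{cheng-yau,mok-yau}. For the bidisc, $b$ is a product of two hyperbolic planes.

\begin{theo}
Let $g$ be a metric on $\Omega$ which equals $b$ outside a compact set $K$. If
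$\Scal^g\geq-24$, then $\vol_g(K)\geq\vol_b(K)$.
\end{theo}

\begin{proof}
For large $j$, the tensor $g_j=b_j+(g-b)$ is a metric on $\Omega_j$, equal to $b_j$ outside
$K$. Apply \eqref{eq-general} to $g_j$, with model $b_j$ and with $p=\Scal^g+24$. The
functions $f_j=\Scal^{g_j}+24-p$ are supported in $K$ and tend uniformly to zero, and the
inequality reads
$$12\bigl(\vol_{g_j}(K)-\vol_{b_j}(K)\bigr)\geq
\int_K\Bigl(f_j-\frac{f_j^2}{48}\Bigr)dv_{g_j}.$$
It remains to let $j\to\infty$.
\end{proof}

\end{document}
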